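\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\large The closure of $p$-resistor networks and of weighted $p$-Dirichlet integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p>1$, we determine which energies on a finite set are limits of traces of $p$-resistor networks. They are exactly the $p$-energies that are contracted by all $1$-Lipschitz maps between finite-dimensional $\ell^p$ spaces. Thus the generalized $p$-contraction property of Kajino and Shimizu, known to be necessary, is also \emph{sufficient}. We deduce that, in dimension at least three, the same property describes the Mosco closure of the integrals $\int a(x)|\nabla u|^p\dd x$, which extends a theorem of Camar-Eddine and Seppecher from $p=2$ to all $p>1$. As an application, the $p$-th power of a norm is a limit of homogenized isotropic $p$-Dirichlet integrands if and only if the normed space is isometric to a subspace of a quotient of an $L^p$ space.
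\end{abstract}

\section{Introduction}

A finite electrical network with conductances $c_{zw}$ has the energy $\sum c_{zw}|y(z)-y(w)|^2$. If voltages can be imposed only on a set $V$ of terminals, then one observes the minimum of this energy over the voltages at the other vertices. The minimum is called the trace of the network on $V$, and it carries the same information as the Dirichlet-to-Neumann map. The continuous counterpart of a network is a composite medium with a scalar conductivity $a$ and energy $\int a|\nabla u|^2\dd x$. When $a$ oscillates rapidly, what is observed is a variational limit of such integrals. The limit may be anisotropic, and if the contrast is high it may be non-local.

In both settings one would like to know which energies can be observed. For quadratic energies, the answer is given by the Markov property $E((u\vee0)\wedge1)\le E(u)$.

\begin{theorem}\label{thm_linear}
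\begin{enumerate}[label=(\alph*)]
\item The traces of networks on a finite set are the non-negative Markovian quadratic forms that vanish on constants.
\item On a cube in $\R^3$, the Mosco limits of the integrals $\int a|\nabla u|^2\dd x$ are the lower semi-continuous non-negative Markovian quadratic forms that vanish on constants.
\item Every uniformly elliptic form $\int A(x)\nabla u\cdot\nabla u\dd x$ is a limit of integrals $\int a|\nabla u|^2\dd x$.
\end{enumerate}
\end{theorem}

Part (a) goes back to Beurling and Deny \cite{BD58}; see also \cite[Chapter 2]{Kig01}. Part (b) was proved by Camar-Eddine and Seppecher \cite{CS02}, following work of Mosco \cite{Mos94}. Part (c) is due to Marino and Spagnolo \cite{MS69}.

When the exponent $2$ is replaced by $p\ne2$, the trace of a network is in general no longer a combination of the terms $|x(z)-x(w)|^p$. This is a basic difficulty in the construction of $p$-energies on fractals, which are obtained as limits of $p$-resistor networks; see \cite{HPS04,CGQ22,Kig23,MS25,Mur26}. Cao, Gu and Qiu \cite{CGQ22} work with the closure of the set of all traces, a class defined only through approximation. Kajino and Shimizu \cite{KS24} start instead from an axiom, the generalized $p$-contraction property. It contains the Markov property and Clarkson's inequalities, and it holds for limits of traces. In homogenization, non-local limits of $\int a|\nabla u|^p\dd x$ were found by Bellieud and Bouchitt\'e \cite{BB98}. For length functionals, Braides, Buttazzo and Fragal\`a \cite{BBF02} showed that isotropic Riemannian metrics approximate general symmetric Finsler metrics, and one might expect the same flexibility of $p$-Dirichlet integrals with $p\neq2$. To our knowledge, the following question has remained open in all three settings.

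\begin{quote}
For $p\ne2$, which energies are limits of $p$-resistor networks, or of weighted $p$-Dirichlet integrals?
\end{quote}

Our main result answers it for networks with any number of terminals. A $p$-energy $E$ on a finite set is a limit of traces if and only if
\begin{equation}\label{eq_intro}
\sum_{j=1}^nE\bigl(T_j(u_1,\ldots,u_m)\bigr)\le\sum_{i=1}^mE(u_i)
\end{equation}
for every $1$-Lipschitz map $T:\ell^p_m\to\ell^p_n$; see Theorem \ref{thm_network}. This is a special case of the axiom of Kajino and Shimizu, so the constructive and the axiomatic approaches lead to the same class.

We then show that, in dimension at least three, \eqref{eq_intro} and lower semi-continuity characterize the Mosco limits of weighted $p$-Dirichlet integrals; see Theorem \ref{thm_Mosco}. For local energies the condition takes a form familiar in Banach space theory. An integral $\int H(x,\nabla u)^p\dd x$ is a limit if and only if almost every norm $H(x,\cdot)$ is that of a subspace of a quotient of $L^p$, and the same class of norms describes the closure of the periodically homogenized integrands; see Theorems \ref{thm_local} and \ref{thm_hom}. In particular, there is no analogue of the density of Riemannian metrics among Finsler metrics. For example, the $\ell^r$ norm occurs precisely when $r$ lies between $2$ and $p$; see Corollary \ref{cor_lr}.

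The proof of Theorem \ref{thm_network} is by duality. We show that every inequality valid for all traces comes from a $1$-Lipschitz map, by testing it on networks whose interior vertices are points of $\ell^p_m$. This argument has close relatives in other fields. They include Ball's duality criterion for Lipschitz extension \cite{Bal92}, the link between vertex sparsifiers and Lipschitz extension found by Makarychev and Makarychev \cite{MM16}, and the description of expressible cost functions on finite domains by weighted polymorphisms \cite{CCCJZ13}. To pass to the continuum, we build a network out of thin conductors in a nearly insulating medium, in the spirit of \cite{CS02}. The local criterion uses a theorem of Kwapie\'n \cite{Kwa72}.

Our continuous results have two limitations. They do not cover the plane, where conductors cannot pass each other. Also, the ratio $\sup a/\inf a$ may tend to infinity along the approximating sequences, and we do not determine the closure for a fixed ratio.

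We fix $p\in(1,\infty)$ and put $p'=p/(p-1)$. All functions are real-valued. We write $|\cdot|$ for the Euclidean norm and for Lebesgue measure, $|\cdot|_r$ for the $\ell^r$ norm, and $\ell^r_m=(\R^m,|\cdot|_r)$. The symbols $\wedge$ and $\vee$ stand for minimum and maximum, $t_+=t\vee0$, and $\osc x=\max x-\min x$. The mean of $u$ over a set $B$ is $u_B$.

\section{Statement of main results}

Let $L$ be either $\R^V$, with $V$ a non-empty finite set, or $L^p(\Omega)$, with $\Omega\subseteq\R^d$ a non-empty bounded connected open set. We call $E:L\to[0,\infty]$ a \emph{$p$-energy} if it is convex, vanishes on constant functions, and satisfies $E(tu)=|t|^pE(u)$ for $t\ne0$. Then $E^{1/p}$ is a semi-norm on $\{E<\infty\}$.

We say that $E$ satisfies the contraction condition \ref{eq_C} if, for all $m,n\ge1$, every $1$-Lipschitz map $T=(T_1,\ldots,T_n):\ell^p_m\to\ell^p_n$, and every $u=(u_1,\ldots,u_m)\in L^m$,
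\begin{equation*}\label{eq_C}\tag*{$\mathrm{C}_p$}
\sum_{j=1}^nE(T_j\circ u)\le\sum_{i=1}^mE(u_i).
\end{equation*}

A \emph{network} with terminals $V$ consists of a finite set $W\supseteq V$ and a conductance $c_{zw}\ge0$ for each unordered pair of distinct points of $W$. Its \emph{trace} is
$$N(x)=\min\Bigl\{\sum_{\{z,w\}}c_{zw}|y(z)-y(w)|^p:\ y\in\R^W,\ y|_V=x\Bigr\},\qquad x\in\R^V.$$
Truncation does not increase the sum, so the minimum is attained by some $y$ with values in $[\min x,\max x]$. The Dirichlet-to-Neumann map of the network is $\frac1p\nabla N$.

Here is our main result.

\begin{theorem}\label{thm_network}
Let $V$ be a finite set and $E:\R^V\to[0,\infty)$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $E$ is a $p$-energy satisfying \ref{eq_C}.
\item $E$ is the pointwise limit of a sequence of traces.
\item For every $\varepsilon>0$, there is a trace $N$ with $E(x)\le N(x)\le E(x)+\varepsilon(\osc x)^p$ for all $x\in\R^V$.
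\end{enumerate}
\end{theorem}

The generalized $p$-contraction property of \cite{KS24} requires that, whenever $0<q_1\le p\le q_2\le\infty$ and $T:\R^m\to\R^n$ satisfies $T(0)=0$ and $|T(s)-T(t)|_{q_2}\le|s-t|_{q_1}$ for all $s,t$,
\begin{equation*}\label{eq_GC}\tag*{$\mathrm{GC}_p$}
\Bigl|\bigl(E(T_j\circ u)^{1/p}\bigr)_{j=1}^n\Bigr|_{q_2}\le\Bigl|\bigl(E(u_i)^{1/p}\bigr)_{i=1}^m\Bigr|_{q_1}.
\end{equation*}

\begin{corollary}\label{cor_GC}
A $p$-energy $E:\R^V\to[0,\infty)$ satisfies \ref{eq_GC} if and only if it is a limit of traces. In particular, \ref{eq_GC} follows from its special case $q_1=q_2=p$.
\end{corollary}

\begin{proof}
Adding constants does not change $E$, so the case $q_1=q_2=p$ is \ref{eq_C}, and Theorem \ref{thm_network} applies. Conversely, the sum $\sum c_{zw}|y(z)-y(w)|^p$ satisfies \ref{eq_GC} by Minkowski's inequality. The property passes to the trace on applying $T$ to minimizing extensions, and it is preserved by pointwise limits.
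\end{proof}

We turn to the continuum. A \emph{weight} is a measurable function $a$ such that $C^{-1}\le a\le C$ for some $C=C(a)$. A \emph{Finsler structure} on $\Omega$ is a function $H:\Omega\times\R^d\to[0,\infty)$, measurable in the first variable, such that each $H(x,\cdot)$ is a norm and $C^{-1}|\xi|\le H(x,\xi)\le C|\xi|$ for some $C=C(H)$. For $u\in W^{1,p}(\Omega)$, let
$$D_a(u)=\int_\Omega a|\nabla u|^p\dd x,\qquad F_H(u)=\int_\Omega H(x,\nabla u)^p\dd x,$$
and let both functionals be $+\infty$ on the rest of $L^p(\Omega)$.

Functionals $F_k$ on $L^p(\Omega)$ \emph{Mosco converge} to $F$ if the following two conditions hold.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $F(f)\le\liminf_kF_k(u_k)$ whenever $u_k\to f$ weakly in $L^p(\Omega)$.
\item\label{M2} Every $f$ is the strong limit of a sequence $u_k$ with $\limsup_kF_k(u_k)\le F(f)$.
\end{enumerate}
They \emph{$\Gamma$-converge} to $F$ if \ref{M2} holds and \ref{M1} holds for strongly convergent sequences.

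\begin{theorem}\label{thm_Mosco}
Let $d\ge3$ and $F:L^p(\Omega)\to[0,\infty]$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $F$ is a lower semi-continuous $p$-energy satisfying \ref{eq_C}.
\item There are weights $a_k$ such that $D_{a_k}$ Mosco converges to $F$.
\item There are weights $a_k$ such that $D_{a_k}$ $\Gamma$-converges to $F$.
\end{enumerate}
\end{theorem}

For local energies, only linear maps $T$ need to be considered. We say that a semi-norm $H$ on $\R^d$ satisfies \ref{eq_SQ} if there are a measure $\nu$, a linear map $J:\R^d\to L^p(\nu)$, and a closed subspace $Z\subseteq L^p(\nu)$ such that
\begin{equation*}\label{eq_SQ}\tag*{$\mathrm{SQ}_p$}
H(\xi)=\dist(J\xi,Z)\quad\text{for all }\xi\in\R^d.
\end{equation*}
For a norm, this says that $(\R^d,H)$ is isometric to a subspace of a quotient of an $L^p$ space. Kwapie\'n's theorem \cite{Kwa72}, applied to the quotient of $\R^d$ by the kernel of $H$, states that \ref{eq_SQ} holds if and only if
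\begin{equation}\label{eq_K}
\sum_{j=1}^nH\Bigl(\sum_{i=1}^mS_{ji}\xi_i\Bigr)^p\le\sum_{i=1}^mH(\xi_i)^p
\end{equation}
for all $m,n\geq 1$, all $\xi_1,\ldots,\xi_m\in\R^d$, and all matrices $S:\ell^p_m\to\ell^p_n$ of norm at most one.

\begin{theorem}\label{thm_local}
Let $d\ge3$ and let $H$ be a Finsler structure on $\Omega$. Then $F_H$ is a Mosco limit, or equivalently a $\Gamma$-limit, of functionals $D_{a_k}$ if and only if $H(x,\cdot)$ satisfies \ref{eq_SQ} for almost every $x\in\Omega$.
\end{theorem}

The homogenized integrand of a $\Z^d$-periodic weight $a$ is given by the cell formula of \cite{Mar78},
$$f_a(\xi)=\min\Bigl\{\int_{(0,1)^d}a|\xi+\nabla\phi|^p\dd x:\ \phi\in W^{1,p}_{\mathrm{loc}}(\R^d)\text{ is }\Z^d\text{-periodic}\Bigr\}.$$

\begin{theorem}\label{thm_hom}
Let $d\ge3$. A function $f:\R^d\to[0,\infty)$ is the pointwise limit of a sequence $f_{a_k}$ if and only if $f^{1/p}$ is a semi-norm satisfying \ref{eq_SQ}.
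\end{theorem}

The criterion is explicit for the classical norms.

\begin{corollary}\label{cor_lr}
Let $d\ge3$ and $1\le r\le\infty$. Then $\int_\Omega|\nabla u|_r^p\dd x$ is a Mosco limit of functionals $D_{a_k}$ if and only if $2\wedge p\le r\le2\vee p$. The same condition is necessary and sufficient for $|\xi|_r^p$ to be a limit of homogenized integrands $f_{a_k}$.
\end{corollary}

\begin{proof}
We have to decide when $|\cdot|_r$ satisfies \ref{eq_SQ}. If $p\le r\le2$, then $\ell^r_d$ embeds isometrically in $L^p$; see \cite[Section 6.4]{AK06}. If $2\le r\le p$, then $\ell^{r'}_d$ embeds isometrically in $L^{p'}$, so $\ell^r_d$ is a quotient of $L^p$.

Conversely, $L^p$ has modulus of convexity of power type $2\vee p$ and modulus of smoothness of power type $2\wedge p$, and both properties pass to subspaces and quotients; see \cite[Section 1.e]{LT79}. Testing them on $e_1\pm te_2$ gives
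$$ct^{2\vee p}\le|e_1+te_2|_r-1\le Ct^{2\wedge p}$$
for small $t>0$. This forces $2\wedge p\le r\le2\vee p$.
\end{proof}

\begin{remark}
For $p=2$, Clarkson's inequalities reduce to the parallelogram law, so by Theorem \ref{thm_linear} they characterize the limits when combined with the Markov property. This fails for every $p\ne2$. Indeed, $\int_\Omega|\nabla u|_{p'}^p\dd x$ is Markovian, and the usual interpolation proof shows that $L^p(\Omega;\ell^{p'}_d)$ satisfies the same Clarkson inequalities as $L^p$. By Corollary \ref{cor_lr}, this energy is not a limit of weighted $p$-Dirichlet integrals.
\end{remark}

Section \ref{sec_network} contains the proof of Theorem \ref{thm_network}, and Section \ref{sec_Mosco} that of Theorem \ref{thm_Mosco}. Theorems \ref{thm_local} and \ref{thm_hom} are proved in Section \ref{sec_local}. The construction of a weight from a network, which is used in Sections \ref{sec_Mosco} and \ref{sec_local}, is carried out in Section \ref{sec_wiring}.

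\section{Proof of Theorem \ref{thm_network}}\label{sec_network}

We begin with the elementary properties of traces.

\begin{lemma}\label{lem_trace}
The traces on $V$ form a convex cone. Each of them is a $p$-energy satisfying \ref{eq_C}.
\end{lemma}

\begin{proof}
Scaling the conductances scales the trace. If two networks are glued along $V$, with their other vertices kept distinct and the conductances between terminals added, then their traces add. A trace is convex, being a partial minimum of a convex function. It is clearly homogeneous and vanishes on constants.

Let $y_i$ be a minimizing extension of $u_i$, and let $y=(y_1,\ldots,y_m)$. Then $T_j\circ y$ extends $T_j\circ u$, whence
$$\sum_jN(T_j\circ u)\le\sum_{\{z,w\}}c_{zw}|T(y(z))-T(y(w))|_p^p\le\sum_{\{z,w\}}c_{zw}|y(z)-y(w)|_p^p=\sum_iN(u_i).\qedhere$$
\end{proof}

The main step is a converse: all inequalities valid for traces arise in this way.

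\begin{proposition}\label{prop_extension}
Let $u:V\to\R^m$ and $v:V\to\R^n$. Assume that
\begin{equation}\label{eq_valid}
\sum_{j=1}^nN(v_j)\le\sum_{i=1}^mN(u_i)\quad\text{for every trace }N.
\end{equation}
Then there is a $1$-Lipschitz map $T:\ell^p_m\to\ell^p_n$ with $T\circ u=v$.
\end{proposition}

\begin{proof}
Choose a cube $Q=[-M,M]^n$ containing $v(V)$. Let $P\subseteq\R^m$ be a finite set containing $u(V)$, and let $W$ be the disjoint union of $V$ and $P$. Define $\iota:W\to\R^m$ to be $u$ on $V$ and the inclusion on $P$. The set $\mathcal K$ of maps $g:W\to Q$ with $g|_V=v$ is compact and convex. For each pair $\{z,w\}\subseteq W$, consider the continuous convex function
$$\varphi_{zw}(g)=|g(z)-g(w)|_p^p-|\iota(z)-\iota(w)|_p^p,\qquad g\in\mathcal K.$$

Take any conductances $c$ on $W$, with trace $N$. Each $v_j$ has a minimizing extension with values in $[-M,M]$, and the $i$-th coordinate of $\iota$ extends $u_i$. Hence by \eqref{eq_valid},
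\begin{equation}\label{eq_minimax}
\min_{g\in\mathcal K}\sum_{\{z,w\}}c_{zw}\varphi_{zw}(g)\le\sum_jN(v_j)-\sum_iN(u_i)\le0.
\end{equation}

We claim that some $g\in\mathcal K$ satisfies $\varphi_{zw}(g)\le0$ for all pairs. Let $\mathcal A$ be the set of families $t=(t_{zw})$ for which there is $g\in\mathcal K$ with $t_{zw}\ge\varphi_{zw}(g)$ for all pairs. This set is closed and convex. If the claim fails, then $0\notin\mathcal A$, so there are $c$ and $\delta>0$ such that $\sum c_{zw}t_{zw}\ge\delta$ on $\mathcal A$. Since $\mathcal A$ is stable under increasing any coordinate, $c_{zw}\ge0$. This contradicts \eqref{eq_minimax}.

For such a $g$, the restriction $g|_P$ is $1$-Lipschitz. If $z\in V$, then the vertices $z\in V$ and $u(z)\in P$ have the same image under $\iota$, so $g(u(z))=g(z)=v(z)$.

Now let $P$ run through an increasing sequence of finite sets with dense union. All the maps obtained take values in $Q$, so a diagonal subsequence converges at every point of the union. The limit is $1$-Lipschitz and sends $u(z)$ to $v(z)$ for each $z\in V$. Its continuous extension to $\R^m$ is the required map.
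\end{proof}

We shall use the following fact several times: if finite convex functions on a Euclidean space converge on a dense set to a finite convex function, then they converge uniformly on compact sets \cite[Theorem 10.8]{Roc70}.

\begin{proof}[Proof of Theorem \ref{thm_network}]
Clearly (c) implies (b), and (b) implies (a) by Lemma \ref{lem_trace}.

Assume (a), and let $x_1,x_2,\ldots$ be dense in $\R^V$. Fix $k$. We claim that $(E(x_i))_{i\le k}$ lies in the closure of the convex cone $\{(N(x_i))_{i\le k}:N\text{ is a trace}\}\subseteq\R^k$. If not, there is $\lambda\in\R^k$ such that
$$\sum_i\lambda_iE(x_i)<0\le\sum_i\lambda_iN(x_i)\quad\text{for every trace }N.$$
Put $u_i=(\lambda_i)_+^{1/p}x_i$ and $v_i=(-\lambda_i)_+^{1/p}x_i$. By homogeneity, \eqref{eq_valid} holds, while $\sum_iE(v_i)>\sum_iE(u_i)$. By Proposition \ref{prop_extension}, this contradicts \ref{eq_C}.

Thus there are traces $N_k$ with $|N_k(x_i)-E(x_i)|\le1/k$ for $i\le k$. They converge to $E$ uniformly on $[0,1]^V$. Both $N_k$ and $E$ are homogeneous and invariant under adding constants. Therefore, for given $\delta>0$ and large $k$,
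$$|N_k(x)-E(x)|\le\delta(\osc x)^p\quad\text{for all }x\in\R^V.$$
The function $N(x)=N_k(x)+\delta\sum_{\{z,w\}\subseteq V}|x(z)-x(w)|^p$ is a trace, and
$$E(x)\le N(x)\le E(x)+\delta\bigl(1+(\#V)^2\bigr)(\osc x)^p.$$
This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm_Mosco}}\label{sec_Mosco}

The necessity of \ref{eq_C} comes from the chain rule.

\begin{lemma}\label{lem_chain}
Let $H$ be a Finsler structure such that $H(x,\cdot)$ satisfies \eqref{eq_K} for almost every $x$. Then $F_H$ is a lower semi-continuous $p$-energy satisfying \ref{eq_C}. The Euclidean norm satisfies \eqref{eq_K}, so the conclusion holds for every $D_a$.
\end{lemma}

\begin{proof}
It is clear that $F_H$ is a $p$-energy. If $u_k\to u$ in $L^p(\Omega)$ and $F_H(u_k)$ is bounded, then $u_k\to u$ weakly in $W^{1,p}(\Omega)$. As $F_H$ is convex and continuous on that space, it is lower semi-continuous on $L^p(\Omega)$.

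To prove \ref{eq_C}, we may assume that all $u_i$ belong to $W^{1,p}(\Omega)$. If $T$ is smooth, then $\nabla(T_j\circ u)=\sum_i\partial_iT_j(u)\nabla u_i$, and $DT$ has norm at most one from $\ell^p_m$ to $\ell^p_n$. Integrating \eqref{eq_K} gives \ref{eq_C}. A general $T$ is the uniform limit of its mollifications, which are $1$-Lipschitz, and we conclude by lower semi-continuity.

Finally, $\sum_j|\sum_iS_{ji}\xi_i\cdot\theta|^p\le\sum_i|\xi_i\cdot\theta|^p$ for every unit vector $\theta$. Averaging over $\theta$ gives \eqref{eq_K} for the Euclidean norm.
\end{proof}

For the converse, we need to realize networks by weights. We state the result in a form that also covers periodic media. Consider one of the following two cases.
\begin{enumerate}[label=(\Roman*)]
\item $X=Y=\Omega$, $\Lambda=\{0\}$, and the parameter $\xi$ below is always $0$.
\item $X=\R^d$, $Y=(0,1)^d$, $\Lambda=\Z^d$, and $\xi\in\R^d$.
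\end{enumerate}
In case (I), let $\mathcal U_0=W^{1,p}(\Omega)$. In case (II), let $\mathcal U_\xi$ consist of all $u\in W^{1,p}_{\mathrm{loc}}(\R^d)$ such that $u(x)-\xi\cdot x$ is $\Lambda$-periodic.

Let $W$ be a finite set. Suppose that we are given finitely many edges $e$, each with endpoints $e^-,e^+\in W$, a shift $h_e\in\Lambda$, and a conductance $c_e>0$. Loops and multiple edges are allowed. Put
\begin{equation}\label{eq_G}
G(y,\xi)=\sum_ec_e\bigl|y(e^+)+h_e\cdot\xi-y(e^-)\bigr|^p,\qquad y\in\R^W.
\end{equation}

\begin{proposition}\label{prop_wiring}
Let $d\ge3$. For each $w\in W$, let $B_w\subseteq X$ be a non-empty finite union of closed balls. Assume that all these balls and their $\Lambda$-translates are pairwise disjoint. Then for every $\varepsilon>0$, there is a $\Lambda$-periodic weight $a$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For all $y$ and $\xi$, there is $u\in\mathcal U_\xi$ such that $u=y(w)$ on each $B_w$ and
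$$\int_Ya|\nabla u|^p\dd x\le G(y,\xi)+\varepsilon(|y|_1+|\xi|)^p.$$
In case (I), we may require in addition that $|u|\le|y|_1$ on $\Omega$.
\item If $u\in\mathcal U_\xi$ and $y(w)=u_{B_w}$ for $w\in W$, then
$$G(y,\xi)\le(1+\varepsilon)\int_Ya|\nabla u|^p\dd x.$$
\end{enumerate}
\end{proposition}

We prove this in Section \ref{sec_wiring}.

\begin{proof}[Proof of Theorem \ref{thm_Mosco}]
Clearly (b) implies (c). Assume (c). A $\Gamma$-limit is lower semi-continuous, and it inherits convexity, homogeneity, and vanishing on constants. Given $u_1,\ldots,u_m$, take sequences $u_i^k\to u_i$ as in \ref{M2}. Then $T_j\circ u^k\to T_j\circ u$ in $L^p(\Omega)$, so Lemma \ref{lem_chain} gives
$$\sum_jF(T_j\circ u)\le\liminf_k\sum_jD_{a_k}(T_j\circ u^k)\le\limsup_k\sum_iD_{a_k}(u^k_i)\le\sum_iF(u_i).$$
Hence (a) holds.

It remains to derive (b) from (a). Since $L^p(\Omega)\times\R$ is separable, we can choose $f_1,f_2,\ldots$ such that the points $(f_i,F(f_i))$ form a dense subset of $\{(f,F(f)):F(f)<\infty\}$. In the first two steps we fix $k\geq1$ and construct $a_k$, omitting the index $k$ from auxiliary objects.

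\emph{Step 1: a finite-dimensional energy.} Let $\{A_v\}_{v\in V}$ be the non-empty intersections of $\Omega$ with the open cubes of a dyadic grid. For $x\in\R^V$, write $Ix=\sum_vx(v)1_{A_v}$. We take the grid so fine that the cubes have diameter at most $1/k$ and that, for each $i\le k$, there is $x^i\in\R^V$ with $\|f_i-Ix^i\|_p^p\le k^{-2}$. Define
$$E_k(x)=\inf_{g\in L^p(\Omega)}\bigl\{F(g)+k\|g-Ix\|_p^p\bigr\}.$$
This is a finite $p$-energy on $\R^V$, and $E_k(x^i)\le F(f_i)+1/k$ for $i\le k$.

It also satisfies \ref{eq_C}. Indeed, let $u\in(\R^V)^m$ and $g\in L^p(\Omega)^m$. We have $I(T_j\circ u)=T_j(Iu_1,\ldots,Iu_m)$ almost everywhere. Using $T_j\circ g$ as a competitor, we obtain
$$\sum_jE_k(T_j\circ u)\le\sum_j\bigl(F(T_j\circ g)+k\|T_j\circ g-I(T_j\circ u)\|_p^p\bigr)\le\sum_i\bigl(F(g_i)+k\|g_i-Iu_i\|_p^p\bigr),$$
and we take the infimum over $g$.

\emph{Step 2: the weight.} By Theorem \ref{thm_network}, there is a network on some $W\supseteq V$ whose trace satisfies $N\ge E_k$ and $N(x^i)\le F(f_i)+2/k$ for $i\le k$. Let $y^i\in\R^W$ be a minimizing extension of $x^i$. Choose $\eta\in(0,\frac1{2k})$ such that
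$$\eta|\Omega|(2|y^i|_1)^p\le1/k\quad\text{for }i\le k.$$
For $v\in V$, the Vitali covering theorem provides a finite union $B_v\subseteq A_v$ of disjoint closed balls with $|B_v|\ge(1-\eta)|A_v|$. For $w\in W\setminus V$, choose disjoint closed balls $B_w$ in the non-empty open set $\Omega\setminus\bigcup_{v\in V}B_v$.

Apply case (I) of Proposition \ref{prop_wiring} with a sufficiently small $\varepsilon\leq1/k$, and call the resulting weight $a_k$. By part (a), for each $i\le k$ there is $u^i_k\in W^{1,p}(\Omega)$ with
\begin{equation}\label{eq_upper}
D_{a_k}(u_k^i)\le F(f_i)+\frac3k,\qquad\|u_k^i-Ix^i\|_p^p\le\frac1k.
\end{equation}
For the second bound, note that $u_k^i-Ix^i$ vanishes on $\bigcup_{v\in V}B_v$ and is bounded by $2|y^i|_1$ elsewhere. By part (b) and $E_k\le N$,
\begin{equation}\label{eq_lower}
E_k\bigl((u_{B_v})_{v\in V}\bigr)\le\Bigl(1+\frac1k\Bigr)D_{a_k}(u)\quad\text{for all }u\in L^p(\Omega).
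\end{equation}

\emph{Step 3: proof of \ref{M2}.} We may assume that $F(f)<\infty$. Choose $i(k)\le k$ such that $f_{i(k)}\to f$ and $F(f_{i(k)})\to F(f)$. By \eqref{eq_upper} and the choice of $x^i$, the sequence $u_k^{i(k)}$ has the required properties.

\emph{Step 4: proof of \ref{M1}.} Let $u_k\to f$ weakly. After passing to a subsequence, we may assume that $D_{a_k}(u_k)$ has a finite limit. With the sets of stage $k$, put $\bar u_k=\sum_{v\in V}(u_k)_{B_v}1_{A_v}$. Jensen's inequality gives $\|\bar u_k\|_p^p\le2\|u_k\|_p^p$. For $\psi\in C_c(\Omega)$,
$$\int_\Omega\bar u_k\psi\dd x=\int_\Omega u_k\psi_k\dd x,\qquad\text{where }\psi_k=\sum_{v\in V}\frac{|A_v|}{|B_v|}\psi_{A_v}1_{B_v}.$$
The functions $\psi_k$ are uniformly bounded and converge to $\psi$ in measure, hence in $L^{p'}(\Omega)$. It follows that $\bar u_k\to f$ weakly.

By \eqref{eq_lower}, there are $g_k\in L^p(\Omega)$ with
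$$F(g_k)+k\|g_k-\bar u_k\|_p^p\le\Bigl(1+\frac1k\Bigr)D_{a_k}(u_k)+\frac1k.$$
Thus $g_k\to f$ weakly as well. Being convex and lower semi-continuous, $F$ is weakly lower semi-continuous. Therefore $F(f)\le\liminf_kF(g_k)\le\lim_kD_{a_k}(u_k)$.
\end{proof}

\section{Proofs of Theorems \ref{thm_local} and \ref{thm_hom}}\label{sec_local}

To prove Theorem \ref{thm_local}, we must localize \ref{eq_C}. We fold each function by a fine sawtooth and then cut it off by a minimum. A similar device is used by Sasaya \cite{Sas26} to construct $p$-energy measures.

\begin{proof}[Proof of Theorem \ref{thm_local}]
Sufficiency follows from Lemma \ref{lem_chain} and Theorem \ref{thm_Mosco}. Conversely, suppose that $F_H$ is a $\Gamma$-limit of functionals $D_{a_k}$, so that it satisfies \ref{eq_C}. Fix $\xi_1,\ldots,\xi_m\in\R^d$ and a matrix $S:\ell^p_m\to\ell^p_n$ of norm at most one. Write $\zeta_j=\sum_iS_{ji}\xi_i$.

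Let $\varepsilon>0$, $\tau(t)=\dist(t,2\varepsilon\Z)$, and $\kappa=(m+n)^{-1/p}$. Define $T:\R^m\times\R\to\R^{n+m}$ by
$$T(y,s)=\Bigl(\bigl(\tau((Sy)_j)\wedge(\kappa s)_+\bigr)_{j=1}^n,\ \bigl(\tau(y_i)\wedge(-\kappa s)_+\bigr)_{i=1}^m\Bigr).$$
This map is continuous and piecewise affine. On a piece where $s>0$, the last $m$ components vanish, and the derivative of the $j$-th component in a direction $(\dot y,\dot s)$ is either $\pm(S\dot y)_j$ or $\kappa\dot s$. Hence
$$|DT(\dot y,\dot s)|_p^p\le|S\dot y|_p^p+n\kappa^p|\dot s|^p\le|\dot y|_p^p+|\dot s|^p.$$
The final bound holds in the same way where $s<0$. Thus $T:\ell^p_{m+1}\to\ell^p_{n+m}$ is $1$-Lipschitz.

Let $B=B(x_0,r)\subseteq\Omega$ and $g(x)=r^2-|x-x_0|^2$. For $\delta>0$, apply \ref{eq_C} to the functions $\xi_1\cdot x,\ldots,\xi_m\cdot x,\delta g$. Since $0\le\tau\le\varepsilon$, the first $n$ composed functions have gradients $\pm\zeta_j$ almost everywhere on $\{\kappa\delta g>\varepsilon\}$. The last $m$ have gradients $\pm\xi_i$ almost everywhere on $\{\kappa\delta g<-\varepsilon\}$. Therefore
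\begin{align*}
&\int_{\{\kappa\delta g>\varepsilon\}}\sum_jH(x,\zeta_j)^p\dd x+\int_{\Omega\cap\{\kappa\delta g<-\varepsilon\}}\sum_iH(x,\xi_i)^p\dd x\\
&\qquad\le\int_\Omega\sum_iH(x,\xi_i)^p\dd x+\delta^pF_H(g).
\end{align*}
Letting first $\varepsilon\downarrow0$ and then $\delta\downarrow0$, we obtain
$$\int_B\sum_jH(x,\zeta_j)^p\dd x\le\int_B\sum_iH(x,\xi_i)^p\dd x.$$
By the Lebesgue differentiation theorem, for almost every $x$, the norm $H(x,\cdot)$ satisfies \eqref{eq_K} for all rational $\xi_i$ and $S$. The general case follows by continuity.
\end{proof}

We now consider periodic homogenization. For $p$-th powers of semi-norms on $\R^d$, pointwise convergence is the same as uniform convergence on the unit sphere. We may therefore approximate in several successive stages.

\begin{lemma}\label{lem_rational}
If $H$ satisfies \ref{eq_SQ}, then $H^p$ is a limit of functions of the form
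\begin{equation}\label{eq_q}
q(\xi)=\min_{\eta\in\R^l}\sum_{i=1}^sc_i|\alpha_i\cdot\xi+\beta_i\cdot\eta|^p,
\end{equation}
where $l\ge1$, $c_i>0$, $\alpha_i\in\Z^d$, and $\beta_i\in\Z^l$.
\end{lemma}

\begin{proof}
Take a dense sequence $\xi_k$ in $\R^d$, and let $Z_k$ be spanned by the points of $Z$ nearest to $J\xi_1,\ldots,J\xi_k$. Then $\dist(J\xi,Z_k)\to H(\xi)$. So we may assume that $Z$ has a finite basis $b_1,\ldots,b_l$.

Approximate $Je_1,\ldots,Je_d,b_1,\ldots,b_l$ in $L^p(\nu)$ by simple functions with rational values, and consider the corresponding perturbations of $\min_\eta\|J\xi+\sum_k\eta_kb_k\|_p^p$. As the $b_k$ are linearly independent, the minimizers stay bounded for fixed $\xi$, so the minima converge to $H(\xi)^p$. For simple functions the integral is a finite sum, and clearing denominators gives \eqref{eq_q}. If $Z=\{0\}$, take $l=1$ and $\beta_i=0$.
\end{proof}

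We realize the free variable $\eta$ as a gradient in $l$ additional lattice directions.

\begin{lemma}\label{lem_periodic}
Every function \eqref{eq_q} is a limit of functions $\xi\mapsto\min_yG(y,\xi)$, with $G$ as in \eqref{eq_G} and $\Lambda=\Z^d$.
\end{lemma}

\begin{proof}
For a large integer $R$, let $W=\{1,\ldots,R\}^l$ and $W_i=\{z\in W:z+\beta_i\in W\}$. For each $i$ and each $z\in W_i$, introduce an edge from $z$ to $z+\beta_i$ with shift $\alpha_i$ and conductance $c_iR^{-l}$. Writing $d_i(z)=y(z+\beta_i)-y(z)$, we have
$$q_R(\xi):=\min_yG(y,\xi)=\min_y\ R^{-l}\sum_ic_i\sum_{z\in W_i}|\alpha_i\cdot\xi+d_i(z)|^p.$$
The choice $y(z)=\eta\cdot z$ shows that $q_R\le q$.

Fix $\xi$, and take a minimizer $y$ for each $R$. Then
\begin{equation}\label{eq_bounded}
R^{-l}\sum_{z\in W_i}|d_i(z)|^p\le C,
\end{equation}
with $C$ independent of $R$. Along a subsequence that realizes $\liminf_Rq_R(\xi)$, we may assume that $t_i^R=R^{-l}\sum_{z\in W_i}d_i(z)$ converges to some $t_i$ for each $i$. Since $R^{-l}\#W_i\to1$, Jensen's inequality yields
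\begin{equation}\label{eq_Jensen}
\liminf_Rq_R(\xi)\ge\sum_ic_i|\alpha_i\cdot\xi+t_i|^p.
\end{equation}

Let $k\in\Z^s$ satisfy $\sum_ik_i\beta_i=0$. Fix a closed lattice path that makes $|k_i|$ steps $\operatorname{sgn}(k_i)\beta_i$ for each $i$. The increments of $y$ sum to zero along every translate of this path contained in $W$. Add these identities over all such translates and divide by $R^l$. A step of type $i$ contributes $\operatorname{sgn}(k_i)R^{-l}$ times the sum of $d_i$ over all but $O(R^{l-1})$ points of $W_i$. By \eqref{eq_bounded} and H\"older's inequality, its contribution is $\operatorname{sgn}(k_i)t_i^R+O(R^{-1/p'})$. Hence $\sum_ik_it_i=0$.

Since the $\beta_i$ are integer vectors, their integer relations span all their real linear relations. Consequently, there is $\eta\in\R^l$ with $t_i=\beta_i\cdot\eta$ for all $i$. Now \eqref{eq_Jensen} gives $\liminf_Rq_R(\xi)\ge q(\xi)$.
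\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hom}]
Each $f_a^{1/p}$ is a semi-norm. If $\phi_i$ is a minimizer for $\xi_i$, then $\sum_iS_{ji}\phi_i$ is a competitor for $\sum_iS_{ji}\xi_i$. As the Euclidean norm satisfies \eqref{eq_K}, so does $f_a^{1/p}$. Both properties pass to pointwise limits, which proves necessity.

For sufficiency, by Lemmas \ref{lem_rational} and \ref{lem_periodic}, it is enough to approximate $f(\xi)=\min_yG(y,\xi)$. Choose disjoint closed balls $B_w\subseteq(0,1)^d$, and let $a_\varepsilon$ be the weight from case (II) of Proposition \ref{prop_wiring}. If $y$ is a minimizer for $\xi$, then
$$\frac{f(\xi)}{1+\varepsilon}\le f_{a_\varepsilon}(\xi)\le f(\xi)+\varepsilon(|y|_1+|\xi|)^p.$$
Hence $f_{a_\varepsilon}\to f$ pointwise as $\varepsilon\downarrow0$.
\end{proof}

\section{Proof of Proposition \ref{prop_wiring}}\label{sec_wiring}

Each vertex will become a connected, highly conducting set, and each edge a small cube placed between two such sets. The rest of the medium will be almost insulating.

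\emph{Step 1: the resistors.} For a small $r>0$, choose closed boxes
$$R_e=z_e+[-2r,2r]\times[-r,r]^{d-1}\subseteq X,$$
one for each edge, such that the boxes, the given balls, and all their $\Lambda$-translates are pairwise disjoint. Let $M_e=z_e+[-r,r]^d$. Denote by $R_e^-$ and $R_e^+$ the interiors of the left and right components of $R_e\setminus M_e$.

The \emph{pieces} of a vertex $w$ are the interiors of the balls of $B_w$, the boxes $R_e^-$ with $e^-=w$, and the boxes $R_e^+-h_e$ with $e^+=w$. The closures of all pieces and of their $\Lambda$-translates are pairwise disjoint.

\emph{Step 2: the conductors.} List the pieces of each vertex. We join each two consecutive pieces $P,P'$ in such a list by a polygonal path in $X$, from a point of $P$ to a point of $P'$. We require that the path avoid all cubes $M_e+h$ with $h\in\Lambda$, as well as the closures of all pieces and translated pieces other than $P$ and $P'$ themselves.

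Such a path exists. One can leave a ball radially, and an end box through its outer end face. Moreover, the complement in $X$ of the balls, the boxes $R_e$, and their translates is open and connected, since these sets form a locally finite family of disjoint compact convex subsets of $X$.

The requirements are preserved by small perturbations of the vertices of the paths. Since $d\ge3$, a generic perturbation makes the paths and all their $\Lambda$-translates pairwise disjoint. To see this, note that two segments with independently chosen endpoints can meet only if the four endpoints are coplanar. If $h\ne0$, then $[x_0,x_1]$ can meet $[x_0,x_1]+h$ only if $x_1-x_0$ is parallel to $h$. It can meet $[x_1,x_2]+h$ only if $x_1-x_0$, $x_2-x_1$, $h$ are linearly dependent. Each of these countably many conditions holds only on a null set of configurations.

Let $U_w$ be the union of the pieces of $w$ and the open $\rho$-neighborhoods of its paths. For small $\rho>0$, the closures of these neighborhoods lie in $X$ and have the same avoidance and disjointness properties as the paths. Thus $U_w$ is connected, and the sets $\overline{U_w}+h$, for $w\in W$ and $h\in\Lambda$, are pairwise disjoint. Put
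$$\Sigma=\bigcup_{w,h}(\overline{U_w}+h)\cup\bigcup_{e,h}(M_e+h).$$
In a neighborhood of $M_e$, the set $\Sigma$ coincides with $R_e$. Also, $R_e^-\subseteq U_{e^-}$ and $R_e^+\subseteq U_{e^+}+h_e$.

For parameters $\delta,K>0$, define the weight
$$a=\delta+K\sum_{w,h}1_{U_w+h}+(2r)^{p-d}\sum_{e,h}c_e1_{M_e+h}.$$
The constants $C$ below may depend on the network and on the sets just constructed, but not on $\delta$ or $K$.

\emph{Step 3: proof of (a).} Given $y$ and $\xi$, define $u$ on $\Sigma$ as follows. On $\overline{U_w}+h$, let $u=y(w)+h\cdot\xi$. On $M_e+h$, let $u$ be the affine function of the first coordinate that goes from $y(e^-)+h\cdot\xi$ to $y(e^+)+(h_e+h)\cdot\xi$. These definitions agree on common faces, and $u$ is locally Lipschitz on $\Sigma$.

The function $u(x)-\xi\cdot x$ is $\Lambda$-periodic, so it defines a Lipschitz function on the compact set $\Sigma/\Lambda$. By McShane's theorem, it has a Lipschitz extension to $X/\Lambda$. We choose such extensions when $(y,\xi)$ is a standard basis vector, and define the others by linearity. In case (I), we truncate the extensions of the basis vectors to $[0,1]$, which ensures that $|u|\le|y|_1$.

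We obtain $u\in\mathcal U_\xi$ with $|\nabla u|\le C(|y|_1+|\xi|)$ and $\nabla u=0$ on each $U_w$. The integral of $|\nabla u|^p$ over $M_e$ is $(2r)^{d-p}|y(e^+)+h_e\cdot\xi-y(e^-)|^p$. Hence
$$\int_Ya|\nabla u|^p\dd x=G(y,\xi)+\delta\int_Y|\nabla u|^p\dd x\le G(y,\xi)+C\delta(|y|_1+|\xi|)^p.$$
This gives (a) if $\delta$ is small enough, whatever the value of $K$.

\emph{Step 4: proof of (b).} Let $u\in\mathcal U_\xi$, $y(w)=u_{B_w}$, and $D=\int_Ya|\nabla u|^p\dd x$. Denote by $m_e^-$ and $m_e^+$ the means of the traces of $u$ on the left and right faces of $M_e$. Integrating along the first coordinate and using Jensen's inequality, we get
$$|m_e^+-m_e^-|^p\le(2r)^{p-d}\int_{M_e}|\nabla u|^p\dd x.$$
The sets $M_e$ and $U_w$ project injectively onto disjoint subsets of $X/\Lambda$. Therefore
\begin{equation}\label{eq_split}
\sum_ec_e|m_e^+-m_e^-|^p\le D,\qquad\sum_w\int_{U_w}|\nabla u|^p\dd x\le\frac DK.
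\end{equation}

Any two pieces of $w$ are linked by a finite chain of overlapping open convex subsets of $U_w$, consisting of pieces and of balls centered on the paths. By the Poincar\'e inequality on these sets, the means of $u$ over any two pieces of $w$ differ by at most $C\|\nabla u\|_{L^p(U_w)}$. By the trace inequality on the boxes, $|m_e^\pm-u_{R_e^\pm}|\le C\|\nabla u\|_{L^p(R_e^\pm)}$. Since $u(x+h_e)=u(x)+h_e\cdot\xi$, it follows from \eqref{eq_split} that
$$|m_e^--y(e^-)|+|m_e^+-y(e^+)-h_e\cdot\xi|\le C(D/K)^{1/p}.$$
Minkowski's inequality and \eqref{eq_split} now give
$$G(y,\xi)^{1/p}\le\bigl(1+CK^{-1/p}\bigr)D^{1/p}.$$
This gives (b) if $K$ is large enough. \qed

\end{document}
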